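\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{con}{Conventions}
\numberwithin{equation}{section}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\newcommand\PP{\mathbb{P}}
\newcommand\CC{\mathbb{C}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\KK{\mathbb{K}}
\newcommand\HH{\mathbb{H}}
\newcommand\OO{\mathcal{O}}
\newcommand\YY{\mathcal{Y}}
\newcommand\mm{\mathfrak{m}}

\title{Good reduction of quintic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

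\begin{document}

\begin{abstract}
We prove the Shafarevich conjecture for quintic surfaces: over the ring of $S$-integers of any number field, there are only finitely many smooth quintic surfaces in $\PP^3$ up to linear isomorphism. The proof applies the subspace theorem on \'etale covers of the moduli space, built from the cohomology of cyclic covers. The geometric input is a vanishing theorem for holomorphic forms that are combinations of invariant cycles, together with an analysis of all degenerations of quintic surfaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a number field $K$ and a finite set $S$ of finite places of $K$. Faltings \cite{Fal83} proved that only finitely many abelian varieties of given dimension over $K$ have good reduction outside $S$, and deduced the same for curves of given genus at least two. Javanpeykar and Loughran \cite{JL17} conjectured that this also holds for hypersurfaces.

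Javanpeykar, Loughran and Mathur \cite{JLM} studied the conjecture by attaching to a hypersurface $f=0$ of degree $r$ the cyclic cover $x_{n+2}^r=f$. They showed that the conjecture in one dimension implies it in all lower dimensions, and they obtained finiteness for double planes from finiteness for their branch curves. Here we put the cyclic cover to a different use. Its cohomology supplies \'etale covers of the moduli space, and on these covers we apply Diophantine approximation. The outcome is an unconditional new case of the conjecture.

\subsection{Quintic surfaces}

The conjecture reads as follows \cite[Conj.~1.1]{JLM}.

\begin{conjecture}\label{conj}
Let $r\geq2$ and $n\geq1$. For all $K$ and $S$, the smooth hypersurfaces of degree $r$ in $\PP^{n+1}_{\OO_{K,S}}$ fall into finitely many linear isomorphism classes.
\end{conjecture}

For surfaces, it is known in degree two \cite{JL17}, three \cite{Scholl}, four \cite{Andre} and six \cite{JL18}. It is also known for a few cubic and quartic hypersurfaces of higher dimension \cite{Andre,JL17}. In degree at least three, these proofs all reduce to the unit equation or to abelian varieties, and no such reduction is known for quintic surfaces. For large $n$ and $r$, Lawrence and Venkatesh \cite{LV} proved that the hypersurfaces in question are not Zariski dense in moduli when $K=\QQ$. Ellenberg, Lawrence and Venkatesh \cite{ELV} proved that they are sparse when counted by height. Our main result gives finiteness.

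\begin{theorem}\label{thm:main}
For every number field $K$ and every finite set $S$ of finite places of $K$, there are only finitely many $\OO_{K,S}$-linear isomorphism classes of smooth quintic surfaces in $\PP^3_{\OO_{K,S}}$.
\end{theorem}

Combining this with the results just quoted, and with \cite[Prop.~4.5 and Thm.~4.8]{JLM}, gives the following.

\begin{corollary}
Conjecture \ref{conj} holds for surfaces of every degree $r\leq6$. Moreover, let $A$ be an integrally closed $\ZZ$-finitely generated domain of characteristic zero. Up to isomorphism, there are only finitely many smooth quintic surfaces over $A$, and only finitely many smooth uniform cyclic covers of $\PP^3_A$ of degree five branched along a quintic.
\end{corollary}

\subsection{Invariant cycles and critical points}

Integral points on an affine variety are not dense if each boundary divisor breaks into arbitrarily many pieces in \'etale covers (Proposition \ref{prop:split}). We have to verify this condition on \emph{every} subvariety $Z$ of the moduli space, although we know almost nothing about the monodromy on $Z$.

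If the condition fails, then the holomorphic three-form of the cyclic cover has no periods on the cycles that vanish at the boundary. The next result restricts when this can happen.

\begin{theorem}[Informal version of Theorem \ref{thm:critical}]
Let $\YY\to B$ be a projective morphism of smooth varieties, and follow its fibres along any arc in $B$. If a holomorphic top form on these fibres is a combination of cycles from the smooth part of the limit fibre, then it vanishes at every singular point of the limit fibre.
\end{theorem}

This is a global relative of Malgrange's theorem \cite{Mal} that the volume form of an isolated hypersurface singularity has a nonzero vanishing period. It allows non-isolated singularities, and arcs with any order of tangency to the discriminant.

\subsection{Other degrees and dimensions}

We do not prove Conjecture \ref{conj} in general. The arguments of \S\S\ref{sec:integral}--\ref{sec:cycles} are not specific to quintic surfaces. However, the relevant limit of a family of hypersurfaces often lies in a singular degeneration of projective space, as in the work of Hacking \cite{Hacking} and DeVleming \cite{DeV}. In general we do not know how to place such a limit in a family to which Theorem \ref{thm:critical} applies. For quintic surfaces we can treat every possibility. The proof is ineffective.

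\subsection*{Outline of the paper}
In \S\ref{sec:integral} we prove the Diophantine criterion. In \S\ref{sec:cycles} we prove Theorem \ref{thm:critical}, and attach a valuation $\nu$ to any boundary divisor where the criterion fails. In \S\ref{sec:families} we exclude four explicit types of valuation. We locate $\nu$ in \S\ref{sec:valuation}, and exclude the remaining possibilities in \S\ref{sec:cubics}, which ends with the proof of Theorem \ref{thm:main}.

\begin{con}
For a valued field $\KK$, we write $\OO$, $\mm$ and $k$ for the valuation ring, its maximal ideal and the residue field. A bar denotes reduction modulo $\mm$. For a polynomial $g$, we write $|g|$ for the largest absolute value of a coefficient, and $g^*$ for the reduction of a scalar multiple of $g$ of norm one.

Throughout, $Q=x_1x_3-x_2^2$. On the cone $Q=0$ in $\PP^3_k$ we write $(x_1,x_2,x_3)=(u^2,uv,v^2)$. When we speak of the degree of a polynomial in $u,v,x_0$, these variables have degrees $1,1,2$. A subvariety of $\PP^3$ is \emph{nondegenerate} if it lies in no plane.
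\end{con}

\section{Integral points and splitting of the boundary}\label{sec:integral}

Let $Z$ be a smooth connected variety over $\overline\QQ$ of dimension $d\geq1$. Let $\overline Z$ be a smooth projective compactification whose boundary $\partial Z=\sum D_i$ has simple normal crossings.

\begin{definition}
A component $D_i$ \emph{splits} if the number of prime divisors above $D_i$ is unbounded as we range over the normalisations of $\overline Z$ in connected finite \'etale covers of $Z$.
\end{definition}

The use of covers in which the boundary decomposes appears in \cite{Fal02}. We combine it with the method of Corvaja--Zannier \cite{CZ}, Levin \cite{Levin} and Autissier \cite{Aut}, in the following form.

\begin{theorem}[Ru--Vojta \cite{RV}]\label{thm:RV}
Let $E_1,\dots,E_q$ be nonzero effective Cartier divisors that intersect properly on a projective variety over a number field. Let $L$ be a big divisor, and put
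\[
\beta(L,E)=\liminf_{N\to\infty}\frac{\sum_{m\geq1}h^0(NL-mE)}{N\,h^0(NL)}.
\]
For any finite set of places $S$ and any $\epsilon>0$, the inequality
\[
\sum_j\beta(L,E_j)\,m_S(x,E_j)\leq(1+\epsilon)h_L(x)
\]
holds for all rational points $x$ outside a proper closed subset.
\end{theorem}

\begin{proposition}\label{prop:split}
If $\partial Z$ is big and every $D_i$ splits, then no set of $S$-integral points of $Z$ over a number field is Zariski dense.
\end{proposition}

\begin{proof}
Let $\pi$ be the normalisation of $\overline Z$ in a connected \'etale Galois cover of $Z$. By Abhyankar's lemma, the source of $\pi$ is Cohen--Macaulay, $\pi$ is flat, and the $s_i$ prime divisors above $D_i$ are disjoint. Hence the connected components $D_{ij}$ of the divisors $\pi^*D_i$ are Cartier and intersect properly. Put $L=\pi^*\partial Z=\sum D_{ij}$.

Choose an ample divisor $H_i$ on $D_i$ such that $H_i-\partial Z|_{D_i}$ and $H_i+D_i|_{D_i}$ are very ample. Let $m\leq4N$. Using the Galois symmetry, and filtering the structure sheaf of $m\pi^*D_i$, we get
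\[
h^0(NL)-h^0(NL-mD_{ij})\leq\frac{h^0(NL|_{m\pi^*D_i})}{s_i}
\leq\frac{4N}{s_i}\,h^0\bigl(D_i,\pi_*\OO|_{D_i}(5NH_i)\bigr).
\]
For large $N$ the right side is at most $C\deg(\pi)N^d/s_i$, with $C$ independent of $\pi$. On the other hand, $h^0(NL)\sim\deg(\pi)\operatorname{vol}(\partial Z)N^d/d!$.

We may choose $\pi$ with all the $s_i$ as large as we like. Then $h^0(NL-mD_{ij})\geq\frac12h^0(NL)$ for $m\leq4N$ and large $N$. Thus $\beta(L,D_{ij})\geq2$ for all $i,j$.

By the Chevalley--Weil theorem, a dense set of integral points lifts to a dense set of integral points of the cover, over a fixed number field. These points satisfy $m_S(x,L)=h_L(x)+O(1)$. Theorem \ref{thm:RV} with $\epsilon=\frac12$ bounds $h_L(x)$ outside a proper closed subset. As $L$ is big, this contradicts density.
\end{proof}

\section{Invariant cycles and critical points}\label{sec:cycles}

\subsection{The vanishing theorem}

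Let $B$ be a smooth complex variety and $\YY$ an integral variety. Let $\pi\colon\YY\to B$ be a projective morphism that is smooth of relative dimension $n$ over a dense open subset $B^\circ$.

A \emph{chart} is an open subset of $\YY$ of the form $V/G$. Here $V$ is smooth, affine and flat over $B$, and $G$ is a finite group that acts on $V$ over $B$, freely over $B^\circ$. A \emph{critical point} is a point of such a $V$ at which $V\to B$ is not smooth.

Let $i\colon\Delta\to B$ be a holomorphic disc with $i(\Delta\setminus0)\subset B^\circ$. Write $Y_t$ for the fibre over $i(t)$. A compact $n$-cycle $\zeta$ in $Y_0$ that lies in the smooth locus of $\pi$ deforms to cycles $\zeta(t)$ in the nearby fibres. We identify these with their Poincar\'e duals.

\begin{theorem}\label{thm:critical}
Let $\Omega_t$, for $t\neq0$, be holomorphic $n$-forms on $Y_t$. Suppose that
\begin{equation}\label{eq:inv}
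[\Omega_t]=\sum_ja_j(t)\,\zeta_j(t)
\end{equation}
for cycles $\zeta_j$ as above and functions $a_j\in R=\CC\{t\}$. Then on every chart, $\Omega$ comes from an element of $\Gamma(V,\Omega^n_{V/B})\otimes_{\OO_B}R$. In particular, as a section of $\omega_{V/B}$ along the disc, $\Omega$ vanishes at every critical point above $i(0)$.
\end{theorem}

\begin{proof}
We may assume that $B$ is affine, with \'etale coordinates $b_1,\dots,b_m$. Let $\mu\colon\widetilde\YY\to\YY$ be a resolution that is an isomorphism over the smooth locus of $\YY$. The Gauss--Manin complex of $\widetilde\YY\to B$ is
\[
C^q=\Omega^{m+q}_{\widetilde\YY}[\partial_1,\dots,\partial_m],
\qquad
F^pC^q=\Omega^{m+q}_{\widetilde\YY}\otimes\CC[\partial]_{\leq q-p},
\]
with differential $d-\sum\partial_l\,db_l\wedge$. Where $\pi$ is smooth, it is filtered quasi-isomorphic to the relative de Rham complex.

By Saito's theorem \cite[Thm.~5.3.1]{Saito} (see also \cite{PS}), the filtered direct image of $C$ is strict and is the direct sum of its shifted cohomology modules. Put $\mathcal G=\operatorname{gr}^0_FC$. Strictness says that $\HH^n(\mathcal G)=\HH^n(F^0C)/\HH^n(F^1C)$. The splitting says that this $\OO(B)$-module is a direct summand of $R\Gamma(\mathcal G)[n]$.

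Define an $\OO(B)$-linear map
\[
\lambda\colon\HH^n(F^0C)\to R,\qquad\lambda(\alpha)=\sum_ja_j(t)\int_{\zeta_j(t)}\alpha.
\]
The integrals are holomorphic at $t=0$ because the cycles lie in the smooth locus of $\pi$. For $t\neq0$ we have $\lambda(\alpha)=\int_{Y_t}\alpha\wedge\Omega_t$, so $\lambda$ kills $\HH^n(F^1C)$. We therefore obtain a morphism in the derived category
\[
R\Gamma(\YY,\mu_*\mathcal G)[n]\to R\Gamma(\widetilde\YY,\mathcal G)[n]\to\HH^n(\mathcal G)\xrightarrow{\ \lambda\ }R,
\]
where $\mu_*$ is applied term by term. By Grothendieck duality, this morphism is an element
\[
\xi\in H^0\bigl(R\Gamma(\YY,\Lambda)\otimes^L_{\OO(B)}R\bigr),
\qquad
\Lambda=R\mathcal{H}om(\mu_*\mathcal G,\pi^!\OO_B)[-n].
\]
Over $B^\circ$ we have $\mathcal G\simeq\OO$ and $\Lambda\simeq\Omega^n_{\YY/B}$, and the duality is Serre duality. So $\xi$ agrees with $\Omega$ for $t\neq0$, up to a nonzero constant.

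Now restrict to a chart $V/G$. There $\mu_*\Omega^p_{\widetilde\YY}=(\Omega^p_V)^G$, and the Grothendieck dual of this sheaf is $(\Omega_V^{m+n-p})^G$ \cite[\S1]{Ste}. Hence $\Lambda$ is the $G$-invariant part of the complex
\[
\Sym^n\Omega^1_B\otimes\OO_V\to\dots\to\Omega^1_B\otimes\Omega_V^{n-1}\to\Omega^n_V,
\]
placed in degrees $-n,\dots,0$. Its last cohomology sheaf is $\Omega^n_{V/B}$, so $\xi$ restricts to an element of $\Gamma(V,\Omega^n_{V/B})\otimes R$. Finally, the map $\Omega^n_{V/B}\to\omega_{V/B}$ is the product with $db_1\wedge\dots\wedge db_m$, which vanishes at critical points.
\end{proof}

\subsection{Boundary divisors that do not split}\label{sec:nonsplit}

Let $Z\subset\overline Z$ be as in \S\ref{sec:integral}, now over $\CC$. Let $Y\to Z$ be a smooth projective family of threefolds with $h^{3,0}=1$, and let $\Omega$ be a nonzero holomorphic three-form on its generic fibre. \emph{Suppose that a boundary component $D$ does not split.}

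Let $\KK$ be an algebraic closure of $\CC(Z)$, with an absolute value extending the one defined by $D$. Its residue field $k$ is abstractly isomorphic to $\CC$. Any finite amount of data over $\OO$ spreads out over a smooth variety $T$, generically finite over $\overline Z$. We may assume that $T$ contains a smooth prime divisor $E$ dominating $D$, and that $T\setminus E$ maps to $Z$. A \emph{test disc} is a small disc in $T$ transverse to $E$ at a general point.

A \emph{smooth piece} is a smooth affine $\OO$-scheme $U$ with nonempty special fibre, whose generic fibre is open in $Y_\KK$. A suitable scalar multiple of $\Omega$ is regular on $U$ and nonzero on $U_k$. We call its restriction to $U_k$ the \emph{reduction} of $\Omega$.

\begin{lemma}\label{lem:hodge}
Let $U$ be a smooth piece that is open in a projective model of $Y_\KK$, and suppose that the reduction of $\Omega$ on $U_k$ is not exact. Then \eqref{eq:inv} holds on a test disc, with cycles $\zeta_j$ contained in $U$.
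\end{lemma}

\begin{proof}
Let $e\in E$ be the centre of the disc, and let $I\subset H^3(Y_t,\QQ)$ be the image of $H^3_c(U_e,\QQ)$. After shrinking $T$, the groups $H^3_c(U_e,\QQ)$ form a local system on $E$. So $I$ is preserved by the fundamental group of a punctured tubular neighbourhood of $E$.

Suppose that the orbit of $I$ under $\pi_1(Z)$ were infinite. Then its orbits modulo $N$ would be unboundedly large as $N$ varies. In the cover of $Z$ that trivialises $H^3$ modulo $N$, the number of divisors above $D$ is at least the size of this orbit divided by $\deg(T/\overline Z)$. Thus $D$ would split. Hence the orbit is finite, and after a finite \'etale cover $I$ is a local subsystem of $\mathbb V=R^3\QQ$.

We claim that $I$ is a subvariation of Hodge structure. Specialisation is a morphism of mixed Hodge structures, so $I$ is a mixed Hodge substructure of the limit $V_{\lim}$ on the disc. The algebra $\operatorname{End}(\mathbb V)$ carries a Hodge structure \cite{Del}. The kernel $\mathfrak r$ of the morphism
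\[
\operatorname{End}(\mathbb V)\to\Hom(V_{\lim},V_{\lim}/I)
\]
is therefore a Hodge substructure. As $\mathbb V$ is semisimple, $I=\mathfrak r\mathbb V$. This proves the claim.

Thus $\mathbb V=I\oplus I^\perp$ as variations. Since $h^{3,0}=1$, the form $\Omega$ lies in one of the two summands. Its reduction has a nonzero period, so $\Omega\notin I^\perp$, and hence $\Omega\in I$. The intersection form is nondegenerate on $I$, and the periods of $\Omega$ on cycles in $U$ are holomorphic at $t=0$. This gives \eqref{eq:inv}.
\end{proof}

A valuation $\mu$ of a function field of transcendence degree $d$ over $\KK$ is \emph{divisorial} if it extends the valuation of $\KK$ and there are $t_1,\dots,t_d$ whose residues are algebraically independent over $k$. One sets $\|g\,dt_1\cdots dt_d\|_\mu=|g|_\mu$. A nonzero top form, scaled to have norm one, has a \emph{reduction} at $\mu$, which is a top form on the residue field. We call the reduction \emph{holomorphic} if it is regular on a smooth projective model. The function $\mu\mapsto\|\Omega\|_\mu$ is a version of the weight function of Kontsevich--Soibelman and Musta\c t\u a--Nicaise \cite{MN}.

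\begin{proposition}\label{prop:nu}
There is a divisorial valuation $\nu$ of $\KK(Y)$ with the following properties.
\begin{enumerate}
\item Let $\YY\to B$ be as in Theorem \ref{thm:critical}. Take an $\OO$-point of $B$ whose generic point lies in $B^\circ$ and has fibre $Y_\KK$. Suppose that $\nu$ is the valuation of a component of the special fibre along which $\pi$ is generically smooth. If $\|\Omega\|_\nu=1$, then $\Omega$ vanishes at every critical point of the special fibre.
\item The reduction of $\Omega$ at $\nu$ is holomorphic.
\item If a smooth piece $U'$ carries a regular function $\varphi$ with $|\varphi|_\nu>1$, then the reduction of $\Omega$ on $U'_k$ is exact.
\item We have $\|\Omega\|_\mu<\|\Omega\|_\nu$ for every divisorial valuation $\mu\neq\nu$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take a semistable model. Scale $\Omega$ to be a section of its dualising sheaf that is nonzero on some component of the special fibre, and let $\nu$ be the valuation of that component. Logarithmic forms pull back to logarithmic forms, so $\|\Omega\|_\mu\leq1=\|\Omega\|_\nu$ for all $\mu$.

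Whenever $\|\Omega\|_\mu=1$, the reduction at $\mu$ is a nonzero logarithmic top form. Such a form is not exact on any dense open subset \cite{Del}. Hence Lemma \ref{lem:hodge} applies to arbitrarily small smooth pieces around $\nu$, and Theorem \ref{thm:critical} gives (1).

Apply (1) to the semistable model over $B=T$. It shows that $\Omega$ vanishes along the double locus. So the reduction at $\nu$ has no residues, which is (2).

For (3), choose the piece $U$ around $\nu$ so that $\varphi$ is a constant multiple of a unit on $U$. On a test disc, $|\varphi|$ tends to infinity on the cycles $\zeta_j(t)$, but stays bounded on the cycles that come from $U'$. These two kinds of cycle are thus disjoint for small $t$. By \eqref{eq:inv}, all periods of $\Omega$ on $U'$ vanish.

Finally, if $\mu\neq\nu$, there is a $\varphi$ with $|\varphi|_\mu\leq1<|\varphi|_\nu$. By (3), the reduction at $\mu$ is exact on a dense open subset. Therefore $\|\Omega\|_\mu<1$.
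\end{proof}

\section{Four families of models}\label{sec:families}

From now until \S\ref{sec:proof}, we keep the setting of \S\ref{sec:nonsplit} and assume that
\[
Y_\KK:\quad x_4^5=f(x_0,x_1,x_2,x_3),
\]
where \emph{$f=0$ is a smooth quintic surface that does not have good reduction over $\OO$}. We shall derive a contradiction. Up to a scalar, $\Omega$ is $f^{-4/5}$ times the standard volume form of an affine chart of $\PP^3$.

\subsection{An auxiliary variety}

Take variables $\rho,x_1,x_2,x_3,p_1,p_2$, and put
\begin{gather*}
G=x_1p_1^2-2x_2p_1p_2+x_3p_2^2,\\
\delta=\frac{Q}{\rho^2},\qquad s_1=\frac{x_1p_1-x_2p_2}{\rho},\qquad s_2=\frac{x_3p_2-x_2p_1}{\rho},\qquad z=\frac{G}{\rho^2}.
\end{gather*}
Let $W$ be the spectrum of the $\CC$-algebra generated by the six variables and by $\delta,s_1,s_2,z$. These satisfy
\begin{equation}\label{eq:W}
\begin{aligned}
\rho z&=p_1s_1+p_2s_2, & x_1z&=s_1^2+\delta p_2^2,\\
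x_2z&=\delta p_1p_2-s_1s_2,\qquad & x_3z&=s_2^2+\delta p_1^2.
\end{aligned}
\end{equation}
Thus $\rho,x_1,x_2,p_2,\delta,s_1$ are coordinates on $\{x_1\neq0\}$, and $p_1,p_2,s_1,s_2,\delta,z$ are coordinates on $\{z\neq0\}$.

The form $\rho^{-3}d\rho\,dx_1dx_2dx_3dp_1dp_2$ generates the canonical sheaf on the first open set, by direct substitution. It also does so on the second. Indeed, it is a generator where $\rho\neq0$, and the divisor $\rho=0$ in $\{z\neq0\}$ is irreducible and meets $\{x_1\neq0\}$.

\subsection{The families}

Each family below consists of a cone and a function $F$ of degree five on it. The variables $x_i$ have degree one and $y$ has degree two. The base $B$ is the affine space of all the parameters, namely $\rho,\tau,\sigma$ and the coefficients of the polynomials that appear.

\begin{enumerate}
\item[(I)] The cone is $\mathbb A^4$, and $F$ is any quintic in $x=(x_0,\dots,x_3)$.
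\item[(II)] The cone is $Q=\tau y+\sigma x_0^2$, and $F=\ell(x)y^2+c(x)y+e(x)$.
\item[(III)] The cone is defined in $W\times\mathbb A^2_{x_0,y}$ by
\[
p_1=y,\qquad p_2=m(x_0,x_3),\qquad\delta=\tau y+\sigma x_0^2,
\]
with $m$ a quadratic form, and $F=z+b(x,y)$.
\item[(IV)] The cone is defined in $W\times\mathbb A^2_{x_0,y}$ by
\[
p_1=x_0,\qquad p_2=-x_3,\qquad\delta=\tau y+\sigma x_0^2,
\]
and $F=y(z+\ell y+c)+e_0+e_1s_1+e_2s_2+e_3\delta$, with $\ell,c,e_i$ forms in $x$.
\end{enumerate}

Family (II) is Mori's construction \cite{Mori}. Family (III) is modelled on the degenerations of quintics found by Horikawa \cite{Hor} and Griffin \cite{Gri}.

When $\rho$ and $\tau$ are nonzero, each cone is $\mathbb A^4$ with coordinates $x$. Let $B^\circ$ be the open set where, in addition, $F=0$ is a smooth surface. Let $\YY\to B$ be the closure of the family $x_4^5=F$ over $B^\circ$ in the evident weighted projective space over $B$.

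A \emph{model of type} (I)--(IV) for $f$ is an $\OO$-point of $B$ for which $F$ is proportional to $f$ in suitable coordinates. Suppose that $\bar\tau=0$ and $\bar\ell\neq0$ in type (II), and that $\bar\rho=0$ in types (III) and (IV). Then the part $x_1=1$ of the cone is smooth over $\OO$. Its special fibre has coordinates $x_2,x_0$ together with $x_3$, $y$, $s_1$, $s_1$ in the four types respectively. We call the valuation of this special fibre the \emph{valuation of the model}.

\begin{proposition}\label{prop:standard}
The restriction of $\nu$ to $\KK(\PP^3)$ is not the valuation of a model of type \textup{(I)--(IV)}.
\end{proposition}

\begin{proof}
Suppose that it is. Then $\nu$ is the valuation of a component of the special fibre of $\YY$, and $\pi$ is smooth at the points of this fibre where $x_1x_4\neq0$. By adjunction, a single multiple of $\Omega$ generates the relative dualising sheaf both there and on the charts described below. By Proposition \ref{prop:nu}(1), it suffices to exhibit a critical point.

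In type (I) the total space is smooth, and the special fibre is singular because $f$ has bad reduction.

In type (II), set $y=1$ and take the point $x_0=\dots=x_4=0$. The total space is smooth there, because $\tau=Q-\sigma x_0^2$ and $\bar\ell\neq0$. The differential $d\tau$ vanishes at the point.

In types (III) and (IV), set $z=1$ and take the point where $x_0,y,s_1,s_2$ vanish. By \eqref{eq:W}, these four functions and the parameters other than $\rho$ are local coordinates. Moreover $\rho=p_1s_1+p_2s_2$ has vanishing differential. The equation $x_4^5=F$ is smooth there, since $F=1$ in type (III) and $dF=dy$ in type (IV).

In each case the chart has three-dimensional fibres, so it is flat over $B$. The group $G$ is the group of roots of unity that fix $y$ or $z$.
\end{proof}

\section{The valuation $\nu$}\label{sec:valuation}

\subsection{Discs}

We call the reduction of a form involving radicals holomorphic if it is holomorphic on a finite extension where the form is defined.

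Let $\mu$ be a divisorial valuation of $\KK(t_1,\dots,t_d,z)$, and let $\mu_0$ be its restriction to $\KK(t)$. Over the completed algebraic closure of $\KK(t)$, the valuation $\mu$ extends to the supremum norm of a closed disc $\mathbb D$ in the $z$-line.

\begin{lemma}\label{lem:disc}
Let $\varphi\neq0$ be analytic on $\mathbb D$, and let $c\in\QQ_{>0}$. Suppose that $\varphi^{-c}dt\,dz$ has holomorphic reduction at $\mu$.
\begin{enumerate}
\item The function $\varphi$ has more than $1/c$ zeros in $\mathbb D$, and $\mathbb D$ is the smallest disc containing them.
\item Suppose that $c=4/5$ and $\varphi=a(z-z_1)(z-z_2)$, with $a$ invertible. Then $a(z_1)^{-4/5}(z_1-z_2)^{-3/5}dt$ has holomorphic reduction at $\mu_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Rescale $\mathbb D$ to be the unit disc. The reduction is a form on the base times $P(z)^{-c}dz$, where the roots of $P$ are the reductions of the zeros of $\varphi$. Holomorphy at infinity gives $c\deg P>1$. Holomorphy at a root shows that its multiplicity is less than $1/c$, so the roots are not all equal. This proves (1).

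In (2), put $z=z_1+(z_2-z_1)z'$. The reduction becomes the product of the stated form with $(z'(z'-1))^{-4/5}dz'$, and both factors must be holomorphic.
\end{proof}

By Proposition \ref{prop:nu}(2), the lemma applies to $\nu$ and $f$. We use it in the following way.

\begin{remark}\label{rem:disc}
Choose coordinates on $\PP^3_\OO$, and affine coordinates $t_1,t_2,z$ around the centre of $\nu$ in $\PP^3_k$. Suppose that $f^*$, as a polynomial in $z$, has a root of multiplicity exactly two at this centre. Then $\nu$ is given by the smallest disc containing the corresponding roots $z_1,z_2$ of $f$.

Suppose further that the centre is a curve on which $t_1$ is nonconstant. By Weierstrass preparation, $(z_1-z_2)^2$ is a bounded analytic function of $t_2$ on the residue disc of the curve. Its number of zeros there is the order of vanishing, along the curve, of its normalised reduction. Lemma \ref{lem:disc}, with $c=3/10$, shows that \emph{this number is at least four}. If it equals four, then $\nu$ is determined: on the $t_2$-line it is given by the smallest disc containing the four zeros.
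\end{remark}

\subsection{The centre}

Choose an orthonormal basis $x_0,\dots,x_3$ of the linear forms for the norm $|\cdot/x_4|_\nu$. Then the centre $\Sigma\subset\PP^3_k$ of $\nu$ is nondegenerate. By Proposition \ref{prop:standard}, it is not all of $\PP^3_k$.

\begin{lemma}\label{lem:centre}
One of the following holds.
\begin{enumerate}
\item We have $f^*=\bar\ell\bar q^2$, where $\bar q=0$ is an irreducible quadric containing $\Sigma$.
\item The curve $\Sigma$ is a twisted cubic and $f^*=\bar q\bar c$. Here $\bar q=0$ is a quadric cone, on which the cubic $\bar c=0$ cuts out $2\Sigma$. The cubic is smooth at the generic point of $\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:disc} in a general direction, $f^*$ has multiplicity at least two along $\Sigma$. If $\Sigma$ lies on a multiple component of $f^*=0$, then (1) holds. This covers the case where $\Sigma$ is a surface.

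So let $\Sigma$ be a curve on no multiple component. The multiplicity is exactly two, since otherwise $f^*$ would vanish on all secant lines of $\Sigma$, and these fill $\PP^3$. By Remark \ref{rem:disc}, the transversal singularity is of type $A_j$ with $j\geq3$. A general plane section therefore has $\deg\Sigma\geq3$ singular points, each with $\delta$-invariant at least two.

Suppose that two components contain $\Sigma$. Neither is a plane, and the product of their degrees is at least $2\deg\Sigma$. So they are a quadric and a cubic meeting in $2\Sigma$, and $\deg\Sigma=3$. The quadric is a cone, since a double twisted cubic on a smooth quadric has bidegree $(2,4)$. This is (2).

Suppose that only one component contains $\Sigma$. Its plane sections have arithmetic genus at least six, so $f^*$ is irreducible and $\deg\Sigma=3$. The secant lines make the blow-up of $\Sigma$ into a $\PP^1$-bundle over $\PP^2$. The strict transform of $f^*=0$ has degree one on the fibres, so it is smooth except along the fibres that it contains. But it is singular along a curve that lies in the exceptional divisor and dominates $\Sigma$. Hence it contains infinitely many fibres, which contradicts irreducibility.
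\end{proof}

\subsection{Double quadrics}

Take any coordinates in which $f^*=\bar\ell\bar q^2$ with $\bar q$ irreducible. We may assume that $\bar q$ is $Q$ or $Q-x_0^2$.

Near a smooth point of the quadric with $\bar\ell\neq0$, the form $f$ is a unit times $z^2-\epsilon b$, with $\epsilon\in\mm$ and $\bar b\neq0$ on the quadric. The function $z$ is determined up to a unit and a multiple of $\epsilon$. So neither the divisor of $\bar b$, nor the Gauss valuation $\nu_1$ with $|z|^2=|\epsilon|$, depends on choices. We call the former the \emph{branch divisor}.

\begin{proposition}\label{prop:double}
After a change of coordinates that is trivial modulo $\mm$, the valuation $\nu_1$ is the valuation of a model of one of the following two kinds. In both, the branch divisor is $\theta=0$.
\begin{enumerate}
\item Type \textup{(II)}, with $\bar F=\bar\ell y^2+\bar cy+\bar e$ and $\theta=\bar c^2-4\bar\ell\bar e$.
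\item Type \textup{(III)}, with $\bar m\neq0$. This occurs only if $\bar q=Q$ and $\bar\ell$ is the square of a linear form in $u,v$, which we may then assume to be $u$. We have $\bar F=s_1^2/u^2+\theta/u^3$, where $\theta\in k[u,v,x_0]$ has degree $13$ and
\begin{equation}\label{eq:theta}
\theta\equiv\bar\tau v\bar m^3+u(\bar\sigma x_0^2+\ell'v^2)\bar m^2\pmod{u^2}
\end{equation}
for some linear form $\ell'(x_0,x_3)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a lift $q$ of $\bar q$ with $|q/x_1^2|_{\nu_1}=|\tau|$ minimal. Diagonalise it as $q=Q-\sigma x_0^2$, and put $y=q/\tau$. A multiple $F$ of $f$ then gives a model of type (II) with $\bar F\neq0$. If the residue $\tilde y$ of $y$ at $\nu_1$ is transcendental over the function field of the quadric, we are in case (1).

Otherwise both roots of $F$ reduce to $\tilde y$, so $\bar F=\bar\ell(y-\tilde y)^2$. By minimality $\tilde y$ is not a quadratic form, so it has a pole. As $\bar\ell\tilde y^2$ is regular, the divisor of $\bar\ell$ is not reduced. Hence $\bar q=Q$, and we may take $\bar\ell=u^2$. After adding a quadratic form to $y$, we have $\tilde y=v\bar m/u$ with $\bar m=\bar m(x_0,x_3)\neq0$. Thus
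\[
F=G+b,\qquad G=x_1y^2-2x_2ym+x_3m^2,\qquad|b|<1.
\]

Suppose that $|b|=|\epsilon|>\max(|\tau|,|\sigma|)$ and that $b^*$ is divisible by $uy-v\bar m$. The quotient can be written as $2(u\alpha-v\alpha'+u'y)$. Here $\alpha(x)$ and $\alpha'(x_0,x_3)$ are quadratic forms, and $u'$ is linear in $u,v$. Replace $y,m,u$ by $y+\epsilon\alpha$, $m+\epsilon\alpha'$, $u+\epsilon u'$, the last through the induced linear change of $x_1,x_2,x_3$. Then diagonalise $q$ again, which takes a change of size at most $|\epsilon\tau|$. Since $\bar G=(uy-v\bar m)^2$, this decreases $|b|$.

All these steps take place in a fixed henselian discretely valued subfield of $\KK$, and $|\tau|$ does not change. So the process stops.

Now choose $\rho$ with $|\rho|^2=\max(|\tau|,|\sigma|,|b|)$, and divide $F,\tau,\sigma,b$ by $\rho^2$. This gives a model of type (III). By \eqref{eq:W}, its reduction has the stated form, with
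\[
\theta=\bigl(u(\bar\tau y+\bar\sigma x_0^2)\bar m^2+u^3\bar b\bigr)\big|_{y=v\bar m/u}.
\]
This gives \eqref{eq:theta}. If $\theta=0$, then $\bar\tau=\bar\sigma=0$ by \eqref{eq:theta}, and $\bar b$ is a nonzero multiple of $uy-v\bar m$. The process would then not have stopped. So $\theta\neq0$, the two roots of $F$ have distinct reductions, and the valuation of the model is $\nu_1$.
\end{proof}

If $\Sigma$ were a quadric, Remark \ref{rem:disc} would show that $\nu$ restricts to $\nu_1$. This contradicts Proposition \ref{prop:standard}. Hence \emph{$\Sigma$ is a curve}.

\subsection{Double twisted cubics}

Every twisted cubic on the cone $Q=0$ has an equation $\gamma=t(u,v)x_0+c_3(u,v)$, where $t$ is a nonzero linear form that does not divide $c_3$. A change of coordinates brings this to
\[
\gamma=ux_0+v^3.
\]
Then $\gamma^2$ is the restriction to the cone of the cubic $G$ with $(p_1,p_2)=(x_0,-x_3)$.

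\begin{proposition}\label{prop:ribbon}
The following situation is impossible. The centre of $\nu$ is the twisted cubic $\Gamma=\{Q=\gamma=0\}$. A multiple $F$ of $f$ is an integral polynomial in $x$ and $y=q/\tau$, where $\bar q=Q$ and $|\tau|\leq1$. Its reduction is $y(\bar\ell y+G)$, and $(\bar\ell,\bar\tau)\neq(0,0)$.
\end{proposition}

\begin{proof}
Write $F=y(\ell y+G+c)+e$, where $c$ and $e$ are forms in $x$ of norm less than one.

If $e\equiv\epsilon(qa+Gb)$ modulo $\epsilon\mm$, where $|\epsilon|=|e|$, then replacing $y$ by $y+\epsilon b$ decreases $|e|$. This cannot continue indefinitely, since $f$ is irreducible over every field. So we may assume that $e^*\notin(Q,G)$. Diagonalise $q$ as $Q-\sigma x_0^2$.

Suppose next that $|c|>\max(|\sigma|,|e|)$ and that $c^*$ vanishes on $\Gamma$. Every element of degree three in $k[u,v,x_0]$ is the derivative of $\gamma$ along an infinitesimal graded automorphism. Hence a linear change of size $|c|$ that preserves the cone, together with a change of $\ell$, decreases $|c|$. Diagonalising $q$ again takes a smaller change, and neither $|\sigma|$, $|e|$ nor $e^*$ is affected. By discreteness, this process stops too.

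Let $e_0$ be the remainder of $e$ modulo the ideal $(x_1p_1-x_2p_2,\ x_3p_2-x_2p_1,\ Q)$, with respect to a monomial basis. Choose $\rho$ with
\[
|\rho|=\max\bigl(|\sigma|^{1/2},\ |c|^{1/2},\ |e|^{1/3},\ |e_0|^{1/4}\bigr).
\]
Divide $y,\sigma,c$ by $\rho^2$, and $F$ by $\rho^4$. This gives a model of type (IV). On $x_1=1$, its reduction is
\[
ay^2+(s_1^2+\phi)y+\epsilon_1s_1+\epsilon_0,
\qquad
a=\bar\ell|_\Gamma+\bar\tau v^4,\quad\phi=\bar c|_\Gamma+\bar\sigma v^{10},
\]
with $\epsilon_0,\epsilon_1\in k[v]$. We have $a\neq0$, because $\deg\bar\ell|_\Gamma\leq3$.

We claim that $\phi,\epsilon_0,\epsilon_1$ are not all zero. If $\phi=0$, then $\bar\sigma=0$ and $\bar c|_\Gamma=0$, because $\deg\bar c|_\Gamma\leq9$. By the stopping rule, neither of the first two terms then attains the maximum defining $|\rho|$. If also $\epsilon_0=0$, the last term does not attain it. In that case the original $e$ has $|e|=|\rho|^3$, and $e^*$ is divisible by $\gamma$ but not by $\gamma^2$ on the cone. So $\epsilon_1\neq0$, which proves the claim.

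The discriminant $(s_1^2+\phi)^2-4a(\epsilon_1s_1+\epsilon_0)$ has no cubic term. By the claim, it is not a fourth power. Before rescaling, the reduction of $F$ had transversal type $A_3$ along $\Gamma$, so these four zeros are the only ones in the residue disc. By Remark \ref{rem:disc}, $\nu$ restricts to the valuation of this model. This contradicts Proposition \ref{prop:standard}.
\end{proof}

Taking $\tau=1$ excludes case (2) of Lemma \ref{lem:centre}.

\section{Quadruple twisted cubics}\label{sec:cubics}

\subsection{The remaining cases}

We call a system of coordinates \emph{special} if the following hold:
\begin{itemize}
\item $f^*=\bar\ell\bar q^2$ with $\bar q$ irreducible;
\item the branch divisor has multiplicity at least four along an irreducible nondegenerate curve $\Gamma$;
\item the centre of $\nu$ is a point, closed or generic, of $\Gamma\cap\{\bar\ell\neq0\}$.
\end{itemize}
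By \S\ref{sec:valuation} and Remark \ref{rem:disc}, our original coordinates are special, and in them the centre is the generic point of $\Gamma=\Sigma$.

\begin{lemma}\label{lem:cases}
In special coordinates the quadric is a cone, and $\Gamma$ is a twisted cubic $\gamma=tx_0+c_3=0$. After a change of coordinates over $\OO$, the model of Proposition \ref{prop:double} is one of the following.
\begin{enumerate}
\item[(A)] Type \textup{(II)}, with $\bar F=y(\bar\ell y+\gamma^2)$.
\item[(B)] Type \textup{(II)} or \textup{(III)}, with $\bar\ell$ a quadratic form in $u,v$ that is not divisible by $t$. Moreover $\bar F=\bar\ell y'^2+\gamma^4/\bar\ell$, where $y'=y+\bar c/2\bar\ell$ or $y'=s_1/u^2$ respectively.
\item[(C1)] Type \textup{(II)}, with $\bar F=(vy-2v^3x_0-ux_0^2)(uy+v^5)$.
\item[(C2)] Type \textup{(III)}, with $\bar m=x_3^2$ and $\theta=v(ux_0+v^3)^4$.
\item[(C3)] Type \textup{(III)}, with $\bar m=x_3^2$ and $\theta=u(ux_0+v^3)^4$.
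\end{enumerate}
\end{lemma}

\begin{proof}
The divisor $\theta=0$ has degree $12$ or $13$, so $\deg\Gamma=3$. On a smooth quadric, $\theta$ has bidegree $(6,6)$ and $4\Gamma$ has bidegree $(4,8)$. So the quadric is a cone.

In type (II) we have $\theta=\gamma^4$, that is, $4\bar\ell\bar e=(\bar c-\gamma^2)(\bar c+\gamma^2)$ in $k[u,v,x_0]$. If $\bar\ell$ divides one of the two factors, a shift of $y$ gives (A). Otherwise $\bar\ell$ is a product of two linear forms in $u,v$, one dividing each factor. They are not proportional, since neither divides $\gamma$. If neither is proportional to $t$, we have (B).

In the remaining case we may take $\bar\ell=uv$ and $\gamma=ux_0+v^3$. Then $\bar F=(vy+r)(uy+r')$ with $vr'-ur=\gamma^2$. This determines $r$ and $r'$ up to a shift of $y$, and gives (C1).

In type (III) we have $\theta=l\gamma^4$ with $l$ linear in $u,v$. If $l$ is proportional to $u$ and $t$ is not, we have (B). If neither is proportional to $u$, then $\theta$ modulo $u$ has a prime factor of multiplicity four other than $v$, which contradicts \eqref{eq:theta}. So we may assume that $\gamma=ux_0+v^3$ and that $l$ is $v$ or $u$. Then \eqref{eq:theta} shows that $\bar m$ is proportional to $v^4$. Rescaling $y$ and $\rho$ gives (C2) or (C3).
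\end{proof}

In cases (B) and (C1)--(C3), we may assume that $x_1\neq0$ at the centre of $\nu$. By Remark \ref{rem:disc}, $\nu$ is given by the smallest disc containing two roots of $F$, and these roots have the same reduction on the model. So $\nu$ has a centre on the part $x_1=1$ of the model, and $\bar F$ vanishes there. If we normalise $x_4$ by $x_4^5=F$, this says that
\begin{equation}\label{eq:big}
|x_1/x_4|_\nu>1.
\end{equation}
On any model satisfying \eqref{eq:big}, Proposition \ref{prop:nu}(3) shows that $\Omega$ has exact reduction on every smooth affine open subset of $\{\bar F=1\}$. We shall contradict this.

\subsection{Two forms that are not exact}

\begin{lemma}\label{lem:B}
Suppose that the special fibre of a model is as in \textup{(B)}. Then the reduction of $\Omega$ is not exact on $\{\bar F=1,\ \bar\ell\neq0\}$.
\end{lemma}

\begin{proof}
Take $\gamma=ux_0+v^3$ and $\bar\ell(0,v)=v^2$. The form is $du\,dv\,dx_0\,dy'/d\bar F$. The substitution $(u,x_0)\mapsto(\epsilon u,x_0/\epsilon)$ gives a smooth family whose fibre at $\epsilon=0$ has $\bar\ell=v^2$. A nonzero period persists on nearby fibres, so we may assume that $\bar\ell=v^2$.

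Substitute $v=r^2t^2$, $\gamma=rt^6$, $y'=a/v$ and $x_0=t^6x'$. The form pulls back to a nonzero multiple of
\[
\frac{du\,dr}{u}\cdot\frac{t^5\,dt}{a}
\qquad\text{on}\qquad
\{ux'=r-r^6,\ r\neq0\}\times\{a^2+t^{20}=1,\ t\neq0\}.
\]
The first factor has period $\pm2\pi i(e^{2\pi i/5}-1)$ on the sphere above the segment from $r=1$ to $r=e^{2\pi i/5}$. The second is a nonzero holomorphic form on a curve of genus nine. So the product has a nonzero period.
\end{proof}

This excludes case (B). For the other cases we need the following set-up. Let $\xi_1,\dots,\xi_5$ be integral over $\CC[x^{\pm1}]$, and put
\[
\Phi=x^a(\xi-\xi_5)^{-c}\prod_{i=1}^4(\xi-\xi_i)^{-3/10}\,d\xi,
\qquad a\in\QQ_{>0},\quad c\in\{\tfrac15,\tfrac3{10}\}.
\]
Assume that a power of the coefficient of $d\xi$ is a rational function of $x$ and $\xi$. Assume also that, as $x\to0$, the function $\xi_5$ has a nonzero finite limit, while $\xi_1,\dots,\xi_4$ tend to zero without all being equal.

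The twisted cohomology groups of the punctured $\xi$-lines form a polarised complex variation of Hodge structure $\mathcal H$ of weight one, over the complement of a finite set in the $x$-line. The bundle $\mathcal H^{1,0}$ is spanned by $\Phi$, and $\|\Phi\|^2=\int|\Phi|^2$. For this and for the facts on $\mathcal H$ used below, see \cite{DM}.

\begin{lemma}\label{lem:DM}
Suppose that
\begin{enumerate}
\item $\|\Phi\|\gg|x|^{-1}$ as $x\to\infty$, and
\item the vector of periods of $\Phi$ is $x^\alpha p+O(1)$ as $x\to0$, with $\alpha<0$ and $p\neq0$ constant.
\end{enumerate}
Then $\mathcal H$ has no holomorphic section $\Psi$ with $\nabla\Psi=\Phi\,dx/x$.
\end{lemma}

\begin{proof}
The configuration of the $\xi_i$ is not constant up to affine maps, so the period map is not constant. No subset of the five weights has sum one, so all local monodromies are finite. Hence the Hodge norm is comparable to a flat norm near each puncture.

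The function $\log\|\Phi\|$ is superharmonic on $\CC^\times$. Write $\|\Phi\|\asymp|x-x_j|^{-n_j}$ at the punctures $x_j\in\CC^\times$, where $n_j\geq0$, and $\|\Phi\|\asymp|x|^{\alpha_\infty}$ at infinity. Then
\[
-1\leq\alpha_\infty\leq\alpha-\sum_jn_j.
\]
So $\alpha_\infty<0$, and every $n_j<1$. It follows that a primitive $\Psi$ is bounded near every $x_j$ and near infinity. Near zero, $\Psi$ has no logarithmic term, because it is single-valued. Thus $\Psi-\Phi/\alpha$ is bounded there, by (2).

Consequently the image $\Psi''$ of $\Psi$ in the seminegative bundle $\mathcal H/\mathcal H^{1,0}$ has bounded norm. Its norm is therefore constant, and $\Psi''$ is parallel for the Chern connection. Since $\nabla\Psi\in\mathcal H^{1,0}$, the Higgs field kills the $(1,0)$-component of $\Psi$. The Higgs field is nonzero, so this component vanishes. Then $\nabla\Psi=0$, a contradiction.
\end{proof}

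\begin{remark}\label{rem:periods}
We check condition (2) as follows. Write $\xi_i=x^r\zeta_i$ for $i\leq4$, where the limits $\zeta_i(0)$ are finite and not all equal. The total weight $6/5$ of these four points is not an integer. So the twisted homology is spanned by cycles that stay away from them, which have bounded periods, and by cycles of size $x^r$ around them.

The periods of the latter cycles are $x^\alpha$, with $\alpha=a-r/5$, times integrals that do not all tend to zero. If distinct $\zeta_i$ have distinct limits, these integrals are holomorphic in the $\zeta_i$, in $x^r$ and in $\xi_5$. If a pair $\zeta_i,\zeta_j$ collides, there is an additional term $O(|\zeta_i-\zeta_j|^{2/5})$.
\end{remark}

\subsection{Rescaling the model}\label{sec:rescale}

Consider one of the cases (C1), (C2), (C3), and put
\[
(d,\kappa)=(11,1),\qquad(13,\tfrac12),\qquad(12,2)
\]
respectively. Give $x_1,x_2,x_3,x_0,y$ the \emph{weights} $0,1,2,3,5$. We write polynomials in terms of the monomials not divisible by $x_2^2$.

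Multiply each variable by the corresponding power of a scalar $\lambda$, and multiply $F$ by $\lambda^d$. This gives a member of the same family, in which each parameter $p$ is replaced by $\lambda^{-\operatorname{wt}(p)}p$. The weights of the parameters are as follows.
\begin{itemize}
\item The coefficient of a monomial of weight $j$ has weight $j-d$ in $F$ or $b$, and weight $j-4$ in $m$.
\item In type (II), $\tau$ and $\sigma$ have weights $3$ and $4$.
\item In type (III), $\rho^2,\tau,\sigma$ have weights $d-10$, $13-d$, $14-d$.
\end{itemize}

All parameters of positive weight lie in $\mm$. In type (II) this is clear. In type (III) it follows from \eqref{eq:theta} and the homogeneity of $\bar m$ and $\theta$, since $\theta$ determines $\bar b$ up to multiples of $uy-v^5$, and these have weight at most $12$.

In case (C1) we make one further normalisation. The substitutions $y\mapsto y+ax_0^2$ and $u\mapsto u+a'v$ preserve family (II). Their effect on the coefficients of $x_1x_0^4$ and $x_2x_0^2y$ has invertible Jacobian modulo $\mm$. By Hensel's lemma, we may assume that both coefficients are zero.

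Now choose $\lambda$ with $|\lambda|=\max|p|^{1/\operatorname{wt}(p)}$, the maximum being over the parameters of positive weight. Then $0<|\lambda|<1$. In the \emph{rescaled model}:
\begin{itemize}
\item all parameters are integral;
\item those of negative weight reduce to zero, and those of weight zero are unchanged;
\item at least one parameter of positive weight is a unit;
\item $\nu$ is centred at the origin $P$ of the chart $x_1=1$, so \eqref{eq:big} holds.
\end{itemize}
\emph{From now on we work on the special fibre of the rescaled model, and omit bars.}

The ambient model is smooth at $P$. Suppose that the pair formed by its special fibre and $\frac45\{F=0\}$ were log canonical at $P$. By inversion of adjunction \cite{Kaw}, $\|\Omega\|_\nu$ would then be at most the norm of $\Omega$ at the valuation of that fibre. This contradicts Proposition \ref{prop:nu}(4). So the pair is not log canonical at $P$.

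We make this explicit. Blow up $P$ with weights $(1,3,5)$ in the coordinates $(x_2,x_0,y)$ in type (II), and with weights $(1,3,d/2)$ in $(x_2,x_0,s_1)$ in type (III). The exceptional divisor has log discrepancy $\kappa/5>0$. The part of $F$ of lowest weight is the form in Lemma \ref{lem:cases}, whose zero locus in this chart is singular only above the twisted cubic. So the pair is log canonical above $P$, except possibly at one point.

At that point, Weierstrass preparation writes $\Omega$ as a unit times
\[
x^{\kappa/5}\Bigl(z^2-\prod_{i=1}^4(\xi-\xi_i(x))\Bigr)^{-4/5}dz\,d\xi\,\frac{dx}{x},
\]
where $x=x_0/x_3$ defines the exceptional divisor. Put $r=\min\ord_x(\xi_i-\xi_j)$. Integrate the square of the absolute value over $z$, and then over $\xi$. The result is $O(|x|^{2(\kappa-r)/5-2})$. The pair would therefore be log canonical if $r\leq\kappa$. We conclude that
\begin{equation}\label{eq:contact}
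r>\kappa.
\end{equation}

We now compute in the chart $x_3=1$, where we write $x=x_0$ and $u=x_2$. In each case $F$ is quadratic in one variable. After completing the square and passing to an \'etale cover, $\Omega$ becomes the product of $(z^2-1)^{-4/5}dz$ with a two-form $\omega$ in $x,y$. The first factor is not exact. So \emph{$\omega$ is exact} on the open set where this decomposition holds.

\subsection{Case (C1)}\label{sec:C1}

Here $x_1=u^2+\tau y+\sigma x^2$. Listing the monomials of weight at least $11$ gives
\[
F=-u^2x^2y+u(y^2-2xy+x^2r_2)+p_2y^2+p_4y+xr_4.
\]
The polynomials $p_j,r_j\in k[x]$ have degree at most $j$, and $r_2(0)=-1$, $p_4(0)=1$, $r_4(0)=-2$. Their other coefficients are the parameters of positive weight. The top coefficients of $p_2$ and $p_4$ are $-\tau$ and $-\sigma$.

Put $U=ux^2$, $q=-x^2r_2$, $w=y+g$, and
\[
g=x^2p_2-x=-x+g_2x^2+g_3x^3+g_4x^4.
\]
Then
\[
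x^2F=(y-U+g-x)\bigl((U+g+x)y+q\bigr)+e_1w+e_0,
\]
where
\[
e_1=x^2p_4+x^2-g^2-q,\qquad e_0=x^3r_4-(g-x)q-e_1g.
\]
Put $\phi=q-g^2$. Completing the square in $U$ gives $\omega=x^{-2/5}y^{-1/5}\beta^{-3/10}dx\,dy$ on $\{xy\beta\neq0\}$, where
\begin{align*}
\beta&=(w^2+\phi)^2+4(w-g)(e_1w+e_0)\\
&=w^4+2(\phi+2e_1)w^2+4(e_0-ge_1)w+(\phi^2-4ge_0).
\end{align*}
With $\xi=w/x$, we have $\omega=\pm\Phi\,dx/x$, where $a=c=1/5$. All five points $\xi_i$ are $O(x^3)$ at infinity, so condition (1) of Lemma \ref{lem:DM} holds.

By \eqref{eq:contact}, the coefficients of $w^2$, $w$ and $1$ in $\beta$ have orders at least $5$, $7$ and $9$ at $x=0$. Put $j=\ord e_1$, so that $j\geq3$. If $j\leq5$, then $\ord\phi\geq j$ and $\ord e_0=j+1$. The last coefficient then has order $j+2<9$, which is impossible. Hence
\[
\ord e_1\geq6,\qquad\ord\phi\geq5,\qquad\ord e_0\geq8.
\]

Suppose first that $r\leq3/2$. Then $r$ is $5/4$, $4/3$ or $3/2$. We use Remark \ref{rem:periods}. In the first two cases the $\zeta_i$ have distinct limits, and they are power series in $x^{1/4}$ or $x^{1/3}$. As $|\alpha|\leq1/15$, condition (2) holds. In the third case $\alpha=-1/10$. The limiting quartic is even and is not $\zeta^4$, so at most pairs of roots collide. For such a pair $(\zeta_i-\zeta_j)^2=O(x^{1/2})$. The additional term is $O(x^{1/10})$, so condition (2) holds again. In all three cases, the exactness of $\omega$ contradicts Lemma \ref{lem:DM}.

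Suppose next that $r>3/2$. Then $\ord\phi\geq6$, $\ord e_0\geq10$ and $\ord e_1\geq7$. The first inequality gives $g_4=g_2g_3$. The third gives $e_1=-2g_3g_4x^7-g_4^2x^8$. The coefficient of $x^9$ in $e_0$ is then $g_4^2$, so $g_4=g_2g_3=0$. It follows that $e_1=0$, and that $e_0=0$ because now $\deg e_0\leq7$. Thus
\[
\beta=(w^2-g_3^2x^6)^2.
\]

If $g_3\neq0$, then $r=2$, $\alpha=-1/5$, and the $\zeta_i$ are constant. So Lemma \ref{lem:DM} gives a contradiction again.

If $g_3=0$, then $q=g^2$, and $g_2$ determines all the parameters. In particular $\tau=\sigma=0$. Also $g_2\neq0$, since otherwise every parameter of positive weight would vanish. We find
\[
F=(y-ux^2-2x+g_2x^2)\bigl((u+g_2)y+(1-g_2x)^2\bigr).
\]
Its discriminant with respect to $y$ is $(ux+1)^4$. In homogeneous terms, $\gamma=ux_0+v^3$ and $\ell=v(u+g_2v)$. So this fibre is as in (B), and Lemma \ref{lem:B} gives a contradiction. This excludes (C1).

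\subsection{Case (C2)}\label{sec:C2}

In type (III), the chart $x_3=1$, $y\neq0$ has coordinates $x,y,s_2$, and
\begin{equation}\label{eq:III}
u=\frac{m-\rho s_2}{y},\quad x_1=u^2+\rho^2\delta,\quad F=s_2^2+\delta y^2+b,\quad
\Omega=\frac{ds_2\,dx\,dy}{y\,F^{4/5}}.
\end{equation}
In case (C2) we have $\delta=y+\sigma x^2$, $m=1+m_1x+m_2x^2$, and
\[
b=ux^4+4xy^2+6x^2y+4x^3+b_1x^3y+b_2x^4+b_3x^5.
\]
Completing the square in $s_2$ gives $\omega=y^{-2/5}\beta^{-3/10}dx\,dy$ on $\{xy\beta\neq0\}$, where
\begin{align*}
\beta={}&y(x+y)^4+(\sigma x^2y^4+b_1x^3y^3+b_2x^4y^2+m_1x^5y)\\
&+(b_3x^5y^2+m_2x^6y)-\tfrac14\rho^2x^8.
\end{align*}
Put $\xi=1+x/y$ and $X=x^3/y^2$. Then $\omega=\pm X^{1/10}h^{-3/10}d\xi\,dX/X$, where
\[
h=(\xi-1)\xi^4+XA(\xi)+X^2B(\xi)+CX^3,\qquad\deg A\leq3,\quad\deg B\leq1.
\]
The coefficients of $A,B,C$ correspond to the parameters of positive weight.

The four small roots of $h$ have sum $O(X)$. By \eqref{eq:contact}, each of them is therefore $o(X^{1/2})$. Hence
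\[
h=(\xi-1)\xi^4+c_1X\xi^3+c_2X^2\xi+c_3X^3,\qquad(c_1,c_2,c_3)\neq0.
\]
If $c_2\neq0$, then $r=2/3$. If $c_2=0$ and $c_3\neq0$, then $r=3/4$. Otherwise $r=1$, and $h$ has the constant triple root $\xi=0$. In each case distinct $\zeta_i$ have distinct limits, they are power series in $X^{1/3}$ or $X^{1/4}$, and $-1/10\leq\alpha<0$. The roots are $O(X)$ at infinity. So both conditions of Lemma \ref{lem:DM} hold.

A primitive of $\omega$ may have a pole along $\xi=1$. Its residue there is a flat section of the rank one local system of $X^{1/10}(c_1X+c_2X^2+c_3X^3)^{-3/10}$. This system has nontrivial monodromy at $X=0$, so the residue is zero. The primitive therefore defines a section of $\mathcal H$, which contradicts Lemma \ref{lem:DM}. This excludes (C2).

\subsection{Case (C3)}\label{sec:C3}

We show that the rescaled coordinates are again special, and fall under (B), (C1) or (C2).

Put $R=\rho^2$. In this subsection, we give $x$ and $y$ the degrees $1$ and $2$. Listing the monomials of weight at least $12$ gives
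\[
b=x_1x^4+2u(n+n'x^2y)+b'(x,y),
\]
where $n$ is a combination of $x^3$ and $x^4$, $n'$ is a constant, and $\deg b'\leq5$. Put $A=y^2+Rx^4$ and $m'=m-Rn'x^2$. By \eqref{eq:III}, the critical value of $F$ as a function of $s_2$ is $\beta/A$, where
\begin{equation}\label{eq:beta}
\beta=m'^2x^4+2m'ny-Rn^2+A(\delta A+b''),\qquad b''=b'+n'x^2(m+m').
\end{equation}
Thus $\deg\beta\leq10$. The terms of $\beta$ of lowest order at the origin are $(x+y)^4$.

The sum of the four roots $y_i(x)$ through the origin is holomorphic in $x$. By \eqref{eq:contact}, their differences are $o(x^3)$. So there is a constant $a$ such that $w=y+x-ax^2$ is $O(x^3)$ on all four roots.

Write $\beta=\sum_j\beta_j(x)w^j$, so that $\deg\beta_j\leq10-2j$. We have $\ord\beta_0\geq12$, so $\beta_0=0$. One root is then $w=0$, and all four are $o(x^3)$. Hence $\ord\beta_j>3(4-j)$ for $j\leq3$. This forces
\[
\beta=w^3(wL+cx^4),\qquad L=1+l_1x+l_2x^2+\tau y,\qquad c\in k.
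\]

Let $\eta^2=-R$. On the curve $y=\eta x^2$, formula \eqref{eq:beta} shows that $\beta=(m'x^2+\eta n)^2$ is a square. On this curve $w=x(1+(\eta-a)x)$. Suppose that $c\neq0$. If $\eta\neq a$, then $\beta$ has a zero of order three on the curve. If $\eta=a$, then $\beta$ has degree seven on it. Both are impossible, so
\[
\beta=w^4L.
\]
Now $1+l_1x+(l_2\pm\eta\tau)x^2$ is a square for both signs. Therefore $R\tau=0$.

Over $\OO$, the rescaled model satisfies $Q-\rho^2\sigma x_0^2=\rho^2\tau y$, and we have just shown that $\rho^2\tau\in\mm$. The coefficient of $y^2$ in $\rho^2F$ does not vanish at $P$. So in the rescaled coordinates $f^*=\bar\ell\bar q^2$, with $\bar q$ irreducible and $\bar\ell(P)\neq0$. As $\beta\neq0$, the rescaled model is a model as in Proposition \ref{prop:double}. It has type (II) if $R\neq0$, and type (III) if $R=0$.

Its branch divisor has multiplicity four along the curve given by $w=0$. This curve passes through $P$. Along it, $x_1,x_2,x_3,x_0$ vanish at $P$ to orders $0,1,2,3$, so it is nondegenerate. The rescaled coordinates are therefore special.

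They are not in case (A). Indeed, if $R\neq0$, the part of $RF$ of lowest weight is the square of the irreducible polynomial $uy-v^5$. So $F$ has no factor of the form $y+(\text{quadratic form})$.

They are not in case (C3) either. That case would require $R=\tau=0$, with $\theta/u$ a power of $v$ modulo $u$. By \eqref{eq:theta}, we would have $m=1$. Setting $y=0$ in \eqref{eq:beta} would then give $a=0$ and $L=1$. So $m$ and $\theta$ would be homogeneous for the weights, and all parameters of positive weight would vanish. This contradicts the choice of $\lambda$.

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We first collect what has been proved. The original coordinates are special, and the centre of $\nu$ is the generic point of $\Gamma$. Case (A) is excluded for them by Proposition \ref{prop:ribbon}. Cases (B), (C1) and (C2) are excluded for all special coordinates, by Lemma \ref{lem:B}, \S\ref{sec:C1} and \S\ref{sec:C2}. Case (C3) leads to one of these three, by \S\ref{sec:C3}. Hence the situation assumed at the start of \S\ref{sec:families} cannot occur. In other words, \emph{a boundary divisor along which a family of smooth quintic surfaces does not have potentially good reduction must split.}

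Let $\mathcal C$ be the stack of smooth quintic surfaces over $\overline\QQ$. By \cite{JLlevel}, there is a finite \'etale surjection $M\to\mathcal C$ with $M$ an affine scheme. Since $\gcd(5,4)=1$, there is a family of cyclic covers over $M$ branched along the universal quintic \cite[Prop.~3.26(3)]{JLM}. Its fibres are smooth quintic threefolds, so they have $h^{3,0}=1$.

Suppose that a model of $M$ has infinitely many $S$-integral points over some number field. Their Zariski closure has an irreducible component $Z_0$ of positive dimension. Choose a resolution $Z\to Z_0$, and a simple normal crossings compactification $\overline Z$ that maps to a projective closure of the affine variety $Z_0$. The boundary contains the pullback of the hyperplane at infinity, so it is big. As $Z\to Z_0$ is proper and birational, $Z$ has a dense set of integral points.

The morphism $Z\to\mathcal C$ is proper. So the family of quintics does not have potentially good reduction along any boundary divisor of $Z$, and every boundary divisor splits. This contradicts Proposition \ref{prop:split}.

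Thus $M$ has only finitely many integral points over every ring of $S$-integers. By the Chevalley--Weil theorem for stacks \cite[Thm.~2.3]{JLM}, the stack $\mathcal C$ is arithmetically hyperbolic over $\overline\QQ$. The twisting lemma \cite[Thm.~2.2]{JLM} now gives the theorem, as in \cite[Prop.~4.5]{JLM}.
\qed

\end{document}
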